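\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\E{\mathbf E}\def\P{\mathbf P}\def\Q{\mathbf Q}
\def\R{\mathbf R}\def\Z{\mathbf Z}\def\T{\mathbf T}
\def\CH{\mathcal H}\def\eps{\varepsilon}
\def\Im{\operatorname{Im}}
\def\scal#1{\langle #1\rangle}
\def\tn#1{|\!|\!|#1|\!|\!|}

\title{A symmetry-breaking transition in the stochastic Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the two-dimensional Navier--Stokes equations in a periodic free-slip channel, driven by a noise which is mirror symmetric about the centre line and excites every symmetric mode. Viewed on the torus, the noise has half the period of the domain. For a class of noises containing all sufficiently smooth power laws, we show that lowering the viscosity causes a transition from one to several invariant measures. At every small enough viscosity, there is an invariant measure under which the flow is almost surely not symmetric. No truncation is made, and the symmetric dynamic that loses stability is itself infinite-dimensional and nonlinear.
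\end{abstract}

\tableofcontents

\section{Introduction}

The randomly forced Navier--Stokes equations on $\T^2=(\R/2\pi\Z)^2$ are a standard model for statistically steady turbulence. In vorticity form, they read
\begin{equation}\label{e:NS}
dw=(\hat\nu\Delta w-u\cdot\nabla w)\,dt+dW\;,\qquad u=(\partial_y,-\partial_x)(-\Delta)^{-1}w\;.
\end{equation}
If the noise is rich enough, there is exactly one invariant measure, whatever the viscosity $\hat\nu$ \cite{HM}. If instead the noise has a smaller period than the torus, the flows with that period form an invariant subspace. One expects this subspace to become unstable at high Reynolds number, and a second invariant measure to appear \cite[Rem.~2.4]{HM}. This question was a motivation for the study of the Lorenz system by Coti Zelati and Hairer \cite{CZH}. The aim of this article is to exhibit such a transition for \eqref{e:NS} itself.

Let $\CH$ be the space of real functions in $L^2(\T^2)$ that are odd in $y$. These are the vorticities of flows in the channel $0<y<\pi$ with free-slip walls. We index an orthonormal basis by $j=(k,n)$ with $k\in\Z$ and $n\ge1$, taking $e_j$ proportional to $\cos(kx)\sin(ny)$ for $k\ge0$ and to $\sin(kx)\sin(ny)$ for $k<0$. Set
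\[
H=\overline{\rm span}\{e_j: n\text{ even}\}\;,\qquad H^\perp=\overline{\rm span}\{e_j: n\text{ odd}\}\;.
\]
Thus $H$ consists of the elements of $\CH$ with period $\pi$ in $y$. Equivalently, it consists of the flows that are mirror symmetric about $y=\pi/2$. We take $W=\sum_{e_j\in H}\sigma_j\beta_je_j$, with independent Brownian motions $\beta_j$, and we assume that
\begin{gather}
c|j|^{-\alpha}\le\sigma_j\le C|j|^{-\alpha}\quad\text{for some $\alpha>6$}\;,\label{e:A1}\\
B_1<5B_0\;,\qquad\text{where}\quad B_1=\sum\sigma_j^2\;,\quad B_0=\sum|j|^{-2}\sigma_j^2\;.\label{e:A2}
\end{gather}
Both conditions hold for $\sigma_j=|j|^{-\alpha}$ with any $\alpha>6$. The spaces $H$ and $\CH$ are invariant under \eqref{e:NS}, and $H$ always carries an invariant measure $\mu_0$. The question is whether there is also one on $\CH\setminus H$.

\begin{theorem}\label{theo:main}
Assume \eqref{e:A1} and \eqref{e:A2}. There exist $0<\nu_\star\le\nu^\star<\infty$ such that the following holds for \eqref{e:NS} on $\CH$.
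\begin{enumerate}
\item For $\hat\nu>\nu^\star$, the only invariant probability measure is $\mu_0$.
\item For every $\hat\nu<\nu_\star$, there is an ergodic invariant probability measure $\mu_\star$ with $\mu_\star(H)=0$. Moreover, for every smooth initial condition outside $H$, all limit points of the time-averaged laws of the solution give zero mass to $H$.
\end{enumerate}
As $\hat\nu\to0$, the transverse Lyapunov exponent of $\mu_0$ equals $\hat\nu^{-1/2+o(1)}$.
\end{theorem}

\begin{proof}
The first statement is the classical synchronisation at large viscosity \cite{Mat}. Theorem~\ref{theo:persist} reduces the second one to a lower bound on the growth of infinitesimal perturbations transverse to $H$. Theorem~\ref{theo:lyap} provides this bound, as well as the size of the exponent.
\end{proof}

\begin{remark}
Transitions of this kind are known for the Lorenz system \cite{CZH} and for Lorenz~96 \cite{BBPS}. The closest result is due to Hairer and Stacy \cite{HS}. They treat Galerkin truncations of \eqref{e:NS} forced on the shell $|j|=5$, with a threshold that may depend on the truncation, and find an exponent of order $\hat\nu^{-1/2}$. In all of these works, the dynamic on the invariant subspace is a finite-dimensional Ornstein--Uhlenbeck process. Here it is the full Navier--Stokes dynamic in a channel of half the width. We use no information on $\mu_0$ beyond what follows from It\^o's formula and Girsanov's theorem.
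\end{remark}

\begin{remark}
For the linearised equations driven by power-law noise, Hairer, Punshon-Smith, Rosati and Yi \cite{HPRY} obtained a finite, negative lower bound on the top exponent, building on \cite{HR}. Unique ergodicity of the projective process is shown in \cite{LLL,PSR}. These results do not address the sign of the exponent. We borrow from \cite{HR,HPRY} the idea that noise expels the projective process from high frequencies, but we implement it differently.
\end{remark}

\begin{remark}
The two smallest eigenvalues of $-\Delta$ on $H$ are $4$ and $5$. Condition \eqref{e:A2} therefore asks that the ratio of enstrophy input to energy input lie below the second one. It does not involve $\hat\nu$, and any noise satisfying \eqref{e:A1} also satisfies \eqref{e:A2} once $\sigma_{(0,2)}$ is large enough.
\end{remark}

\begin{remark}
Our noise may be translation invariant in $x$ but, being odd, it is not translation invariant in $y$. It also has infinitely many modes. Theorem~\ref{theo:main} therefore does not settle the conjecture of \cite{HM} in its literal form. The walls are essential in Proposition~\ref{prop:neutral}, where they stop the level sets of the vorticity from winding in the $y$ direction. We also do not prove that $\mu_\star$ is unique, or that $\nu_\star=\nu^\star$.
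\end{remark}

The article is organised as follows. In Section~\ref{sec:notation}, we rescale the equation so that the vorticity is of order one and the viscosity is a small parameter $\nu$. In Section~\ref{sec:control}, we show that the noise can turn any transverse perturbation towards any prescribed direction, at the price of a fixed power of $\nu$. Section~\ref{sec:persist} passes from linear growth to the existence of $\mu_\star$.

The core of the proof is Section~\ref{sec:small}, which rests on two observations. First, each half of the channel has its own Casimirs, and these prevent transverse perturbations from decaying over times of order $\nu^{-\theta}$. Second, with probability $\nu^{o(1)}$ the flow is so close to a large Kolmogorov flow that perturbations grow by an arbitrarily large power of $\nu^{-1}$. Such bursts are rare, but by the first observation almost nothing is lost while waiting for the next one.

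\section{Notations}\label{sec:notation}

Write $G=(-\Delta)^{-1}$ and $\{a,b\}=\partial_ya\,\partial_xb-\partial_xa\,\partial_yb$. Setting $\nu=\hat\nu^{3/2}$ and $w(t)=\hat\nu^{-1/2}\omega(\hat\nu^{-1/2}t)$ turns \eqref{e:NS} into
\begin{equation}\label{e:main}
d\omega=\bigl(\nu\Delta\omega-\{G\omega,\omega\}\bigr)\,dt+\sqrt\nu\,dW\;.
\end{equation}
We refer to \cite{KS} for pathwise well-posedness and the Feller property. From now on $\nu$ is small and $\ell=\log(1/\nu)$. Unless stated otherwise, constants $c$, $C$ and those implicit in $\lesssim$ depend only on the $\sigma_j$. They may change from line to line, also when they appear as exponents.

We write $\|f\|_k=\|(-\Delta)^{k/2}f\|_{L^2}$ for the norm of $\CH^k$, and $\|f\|=\|f\|_0$. Let $m\ge5$ be the integer with $m+1<\alpha\le m+2$. Then $W$ takes values in $\CH^m$, while $\sum\sigma_j^{-2}f_j^2\lesssim\|f\|_{m+2}^2$ for $f\in H$. We set
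\[
\tn{\omega}_I=\sup_{t\in I}\|\omega_t\|_m+\Bigl(\int_I\|\omega_t\|_{m+1}^2\,dt\Bigr)^{1/2}\;,\qquad \Lambda(z)=\frac{\|z\|_5}{\|z\|}\;,
\]
with $\Lambda(0)=\infty$. The linearised nonlinearity and its adjoint are
\[
L_\omega z=\{G\omega,z\}+\{Gz,\omega\}\;,\qquad L_\omega^*z=-\{G\omega,z\}+G\{\omega,z\}\;.
\]
They preserve $H^\perp$ when $\omega\in H$. For integers $r\ge4$ and $0\le k\le r$, one has
\begin{equation}\label{e:bil}
\|L_\omega z\|_{k-1}+\|L^*_\omega z\|_{k-1}\lesssim\|\omega\|_r\|z\|_k\;,\qquad|\scal{z,L_\omega z}|\lesssim\|\omega\|_3\|z\|^2\;.
\end{equation}

Given a path $\omega$ in $H$, let $J_{s,t}$ be the propagator of
\begin{equation}\label{e:lin}
\dot z=\nu\Delta z-L_\omega z\;,
\end{equation}
and let $\|J_{s,t}\|$ be its norm on $H^\perp$. For a stationary solution in $H$, the transverse exponent is $\lambda_\nu=\lim_{t\to\infty}t^{-1}\E\log\|J_{0,t}\|$. The exponent in Theorem~\ref{theo:main} is $\hat\nu^{-1/2}\lambda_\nu$.

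Since advection-diffusion contracts every $L^p$ norm and $W^{1,3/2}\subset L^6$, solutions to \eqref{e:lin} satisfy
\begin{equation}\label{e:L32}
\frac d{dt}\|z\|_{L^{3/2}}\le\|\{Gz,\omega\}\|_{L^{3/2}}\lesssim\|\omega\|_1\|z\|_{L^{3/2}}\;.
\end{equation}
Suppose that $R\ge\nu^{-1}$ and that $\|\omega\|_5\le2R$ on an interval of length $h\le R^{-4}$. By \eqref{e:bil}, energy estimates and interpolation, the propagator $J$ across that interval satisfies
\begin{equation}\label{e:short}
\|Jz\|_k\le2\|z\|_k\quad(0\le k\le5)\;,\qquad\|Jz-z\|_k\lesssim\sqrt{Rh}\,\|z\|_{k+1}\quad(0\le k\le4)\;.
\end{equation}
The same bounds hold for $J^*$.

Split $\omega=\omega^\parallel+\omega^\perp$ along $H\oplus H^\perp$. We consider two settings.
\begin{itemize}
\item[(L)] $\omega$ is a stationary solution in $H$, and $z_t=J_{0,t}z_0$ for some $\mathcal F_0$-measurable $z_0\in H^\perp\setminus\{0\}$.
\item[(N)] $\omega$ is the solution with a given initial condition in $\CH^m\setminus H$, and $z=\omega^\perp$.
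\end{itemize}
The bracket of two elements of $H^\perp$ lies in $H$. In both settings, $z$ therefore solves \eqref{e:lin} exactly, with coefficient $\omega^\parallel$. By Lemma~\ref{lem:freq} it never vanishes, and we set $g(t)=\log\|z_t\|$.

\section{Hypoellipticity and control}\label{sec:control}

The noise reaches $z$ only through the coefficient of \eqref{e:lin}. This is nevertheless enough to keep $z$ away from very high frequencies.

\begin{theorem}\label{theo:tight}
In the setting (L), one has for all $p\ge1$, $t\ge1$ and $T>0$
\[
\E\Lambda(z_t)^p\lesssim_p\nu^{-Cp}\;,\qquad\E|g(t+T)-g(t)|^2\le\nu^{-C}T^2\;.
\]
In the setting (N), the same bounds hold up to factors depending on $\nu$ and $\omega_0$.
\end{theorem}

The main tool is the following anti-concentration estimate. The vector $\phi$ in it may depend on the future of the flow in an arbitrary way.

\begin{proposition}\label{prop:control}
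There exist $b,b'\ge4$ such that the following holds for $R\ge\nu^{-1}$ and $\tau=R^{-b}$. Let $\omega_0\in H\cap\CH^m$ and $z\in H^\perp$ be $\mathcal F_0$-measurable, and let $\phi\in H^\perp$ be a measurable function of $(\omega_t)_{t\ge\tau}$. Then
\[
\P\Bigl(|\scal{\phi,J_{0,\tau}z}|\le R^{-b'}\|\phi\|\|z\|\;,\ \ \Lambda(z)\vee\Lambda(\phi)\vee\tn\omega_{[0,\tau]}\le R\Bigr)\le R^{-1}\;.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{theo:tight}]
Fix $t\ge1/2$ and $R\ge\nu^{-1}$, and set $h=R^{-4}$ and $s=t-h$. Let $\bar\omega$ be the solution in $H$ started from $\omega_s^\parallel$ at time $s$, and let $\bar J$ be its propagator. In the setting (L), $\bar\omega=\omega$. Let $\mathcal G$ be the event $\tn\omega_{[s-h,t]}\vee\tn{\bar\omega}_{[s,t]}\le R$. We claim that, for some $C_1$,
\begin{equation}\label{e:rec}
\P(\Lambda(z_t)>R^{C_1})\le\P(\Lambda(z_s)>e^R)+e^{-R}+\P(\mathcal G^c)\;.
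\end{equation}

Apply Proposition~\ref{prop:control} at time $s$, with $e^R$ in place of $R$ and with $\phi=\bar J^*_{s+\tau,t}e_{(0,1)}$. On $\mathcal G$, \eqref{e:short} gives $\|\phi\|\ge1/2$ and $\|\phi\|_5\le2$. Outside an event whose probability is bounded by the right-hand side of \eqref{e:rec}, we are therefore on $\mathcal G$ and
\[
\|\bar J_{s,t}z_s\|\ge e^{-CR}\|z_s\|\;.
\]
In the setting (L), Lemma~\ref{lem:freq}(b) now gives $\Lambda(z_t)\le R^{C_1}$.

In the setting (N), we distinguish two cases. If $\|z_s\|\ge e^{-R^2}$, then $\|z_{s-h}\|\le e^{R^3}\|z_s\|$. The bound on $\Lambda(z_t)$ follows from Lemma~\ref{lem:freq}(b) on $[s-h,s]$ and Lemma~\ref{lem:freq}(a) on $[s,t]$. If $\|z_s\|<e^{-R^2}$, note that $d=\omega-\bar\omega$ solves $\dot d=\nu\Delta d-L_{\bar\omega}d-\{Gd,d\}$ with $d_s=z_s$. Hence $\|d\|\le2\|z_s\|$ on $[s,t]$, and
\[
\|\{Gd,d\}\|\lesssim\|d\|^{3/2}\|d\|_5^{1/2}\lesssim R\|z_s\|^{3/2}\;.
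\]
Duhamel's formula gives $\|z_t-\bar J_{s,t}z_s\|\le e^{-R^2/3}\|z_s\|$, and we conclude as in the setting (L). This proves \eqref{e:rec}.

By Lemma~\ref{lem:apriori}, $\P(\mathcal G^c)\lesssim_NR^{-N}$ for every $N$, provided that $R\ge\nu^{-C}$. Start from $t_0\ge1$ and $R_0=R$, and iterate \eqref{e:rec} with $R_{k+1}=e^{R_k/C_1}$ and $t_{k+1}=t_k-R_k^{-4}$. The times $t_k$ stay above $1/2$, where $\Lambda(z)$ is almost surely locally bounded. Thus $\P(\Lambda(z_{t_k})>R_k^{C_1})\to0$, and so $\P(\Lambda(z_{t_0})>R^{C_1})\lesssim_NR^{-N}$. This gives the first bound. The second follows from $|\dot g|\le\nu\Lambda(z)^2+C\|\omega\|_3$.
\end{proof}

Proposition~\ref{prop:control} relies on a quantitative irreducibility property of the operators $L_f$. Related qualitative statements are obtained by algebraic means in \cite{BPS,PSR}. We argue in physical space instead.

\begin{proposition}\label{prop:bracket}
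There exists $C$ with the following property. If $K\ge2$ and $z,\phi\in H^\perp$ are unit vectors with $\Lambda(z),\Lambda(\phi)\le K$, then there are basis vectors $f_1,f_2,f_3$ of $H$, with wave numbers at most $K^C$, such that
\[
|\scal{\phi,L_{f_3}L_{f_2}L_{f_1}z}|\ge K^{-C}\;.
\]
\end{proposition}

\begin{proof}
We work on $D=\{0<y<\pi/2\}$, since elements of $H$ and $H^\perp$ are determined by their restrictions to $D$. On $H^\perp$, the operator $G$ is given by the Green function $G(p,q)$ of $D$ with a Dirichlet condition at $y=0$ and a Neumann condition at $y=\pi/2$. By the method of images, it is real analytic for $p\ne q$ in $\bar D$.

Write $\partial=\frac12(\partial_x-i\partial_y)$ and
\[
\mathsf b(\psi,\phi)=\Delta\{\psi,\phi\}-\{\Delta\psi,\phi\}=\{\psi,\Delta\phi\}-16\Im\bigl(\partial^2\psi\,\overline{\partial^2\phi}\bigr)\;.
\]
If $f=-\Delta\chi$ with $\chi\in C_c^\infty(D)$, then $L_fz$ is supported in the support of $\chi$. Integration by parts gives $\int_D\phi\,L_fz=\int_D\chi\,\mathsf b(Gz,\phi)$. Take $f_i=-\Delta\chi_i$, where the $\chi_i$ have disjoint supports, and use this identity three times. We obtain
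\begin{equation}\label{e:triple}
\scal{\phi,L_{f_3}L_{f_2}L_{f_1}z}=4\int_{D^3}\chi_1(p)\chi_2(q)\chi_3(p')\,M(p,q,p')\,dp\,dq\,dp'\;,
\end{equation}
where $M(p,q,p')=\mathsf b(\Psi_p,\Phi_{p'})(q)$ and
\[
\Psi_p(q)=\mathsf b\bigl(Gz,G(\cdot,q)\bigr)(p)\;,\qquad\Phi_{p'}(q)=\mathsf b\bigl(G(\cdot,q),\phi\bigr)(p')\;.
\]

The function $\Psi_p$ is harmonic away from $p$. It depends on $z$ only through $a=\partial^2Gz(p)$, and does so linearly. Likewise, $\Phi_{p'}$ is harmonic away from $p'$ and is linear in $a'=(\partial^2\phi,\nabla\Delta\phi)(p')$. Therefore
\[
M=-16\Im\bigl(\partial^2\Psi_p\,\overline{\partial^2\Phi_{p'}}\bigr)\;,
\]
where $\partial^2\Psi_p$ and $\partial^2\Phi_{p'}$ are meromorphic in $q\in D$. Because of the logarithmic singularity of $G$, the first has a pole at $p$ if $a\neq0$, and the second has a pole at $p'$ if $a'\ne0$. They have no other poles. If $M$ vanished on an open set of $q$'s, their ratio would be real there, and hence constant. This is impossible when $a,a'\ne0$ and $p,p'$ are distinct points of $D$.

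We now make this quantitative. Fix three discs $U_i$ whose doubles $2U_i$ are disjoint and relatively compact in $D$. The function $\int_{U_i}M^2\,dq$ is real analytic in $(p,p',a,a')$ on the compact set $\{p,p'\in\bar D\setminus2U_i,\ |a|=|a'|=1\}$. It can vanish only where
\[
\delta:={\rm dist}(p,\partial D)\,{\rm dist}(p',\partial D)\,{\rm dist}(p,p')
\]
does. \L ojasiewicz's inequality \cite[Thm~6.4]{BM} compares two continuous subanalytic functions on a compact set in exactly this situation, and gives $\int_{U_i}M^2\,dq\gtrsim\delta^C$.

The functions $\partial^2Gz$ and $\partial^2\phi$ have $L^2$ norm at least $1/4$ and Lipschitz constant $\lesssim K$. We can thus choose $p,p'$ with $|a|,|a'|\gtrsim1$ and $\delta\gtrsim K^{-3}$. One of the discs $2U_i$ contains neither point, so $|M(p,q,p')|\ge K^{-C}$ for some $q\in U_i$. Near this triple, $M$ is $\frac12$-H\"older continuous with constant $\lesssim K^2$. Take for the $\chi_i$ bumps of unit mass and radius $K^{-C}$ around the three points. Then \eqref{e:triple} is at least $K^{-C}$ in absolute value, while $\|f_i\|_6\le K^C$.

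Finally, by \eqref{e:bil} the left-hand side of \eqref{e:triple} is $\lesssim K\prod\|f_i\|_4$ for arbitrary $f_i$. We may therefore truncate the $f_i$ at wave number $K^C$. Expanding them in the basis, we retain the largest of the polynomially many terms.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:control}]
Normalise $z$ and $\phi$, and let $C_1$ be the constant of Proposition~\ref{prop:bracket}. There are $\lesssim R^{6C_1}$ triples $(f_1,f_2,f_3)$ with wave numbers at most $R^{C_1}$. Fix one of them, and let $\mathcal E$ be the event in the statement intersected with $\{|\scal{\phi,L_{f_3}L_{f_2}L_{f_1}z}|\ge R^{-C_1}\}$. It suffices to show that $\P(\mathcal E)\le2R^{-6C_1-2}$.

Set $n=\lceil3R^{8(6C_1+2)}\rceil$. We construct $n^3$ perturbations of $\omega$ which have almost the same law as $\omega$ and the same future, but of which only few can belong to $\mathcal E$.

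\medskip\noindent\emph{Step 1.} Cut $[0,\tau]$ into three equal intervals $I_1,I_2,I_3$, and let $\vartheta(t)=\sin^2(3\pi t/\tau)$, which vanishes at their endpoints. Let $s\in\{s_0,2s_0,\dots,ns_0\}^3$, with $s_0$ a negative power of $R$ to be chosen. On $I_i$, solve
\[
\dot\zeta=\nu\Delta\zeta-L_\omega\zeta-s_i\vartheta\{G\zeta,\zeta\}\;,
\]
starting from $f_i$. Then $\omega^s=\omega+s_i\vartheta\zeta$ solves \eqref{e:main} with the additional force $s_i\dot\vartheta\zeta$, and it agrees with $\omega$ at both ends of $I_i$. We switch this force off at time $\tau$, or earlier if $\tn\omega_{[0,t]}$ reaches $R+2$, and we continue $\omega^s$ with the original noise.

Up to that time, and for $s_0$ small, the energy estimate in $\CH^m$ gives $\|\zeta\|_m\le2\|f_i\|_m$. The one in $\CH^{m+1}$ then reads
\[
\frac d{dt}\|\zeta\|_{m+1}^2+\nu\|\zeta\|_{m+2}^2\lesssim\nu^{-1}\bigl(R^2\|\zeta\|_{m+1}^2+\|\omega\|_{m+1}^2\|\zeta\|_m^2\bigr)\;.
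\]
It follows that $\int\|\zeta\|_{m+2}^2\,dt\le R^C$ and, as in \eqref{e:short}, that $\|\zeta-f_i\|_4\le R^C\sqrt\tau$. Here $C$ does not depend on $b$.

The corresponding shift of the $\beta_j$ is adapted and has Cameron--Martin norm at most $R^Cns_0/\tau$. Once $\tau$ is chosen, we take $s_0$ so small that $\tn{\omega^s-\omega}\le1$ up to the switch-off time and, by Girsanov's theorem and Pinsker's inequality,
\begin{equation}\label{e:TV}
\P(\omega\in\mathcal E)\le\P(\omega^s\in\mathcal E)+R^{-6C_1-2}\;.
\end{equation}
If the force is switched off early, then $\tn{\omega^s}_{[0,\tau]}>R$, so that $\omega^s\notin\mathcal E$. Otherwise $\omega^s=\omega$ on $[\tau,\infty)$, so that $\phi$ is the same for all $s$.

\medskip\noindent\emph{Step 2.} In the second case, the propagator of $\omega^s$ across $I_i$ depends only on $s_i$. Call it $S_i(s_i)$. For $s_i\ne s_i'$, Duhamel's formula, \eqref{e:bil} and \eqref{e:short} give
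\[
S_i(s_i)-S_i(s_i')=-\frac\tau6(s_i-s_i')\,(L_{f_i}+E_i)\;.
\]
Here $E_i\colon\CH^{k+2}\to\CH^k$ has norm at most $nR^C\sqrt\tau$ for $k\le2$, while $L_{f_i}$ and $L_{f_i}+E_i$ map $\CH^{k+1}$ to $\CH^k$ with norm at most $nR^C$ for $k\le3$. We choose $b$ so large that the $E_i$ change $\scal{\phi,L_{f_3}L_{f_2}L_{f_1}z}$ by less than $R^{-C_1}/2$.

Suppose that $\omega^s\in\mathcal E$ for some $s$. Then the alternating sum of $\scal{\phi,S_3S_2S_1z}$ over the eight corners of any non-degenerate box $\prod\{s_i,s_i'\}$ has absolute value at least $\frac12(\tau s_0/6)^3R^{-C_1}$. We choose $b'$ so that this exceeds $8R^{-b'}$. The set $\{s:\omega^s\in\mathcal E\}$ then contains no such box.

\medskip\noindent\emph{Step 3.} By three applications of Cauchy--Schwarz, a subset of density $\varrho$ of our grid contains at least $\varrho^8n^6$ boxes. At most $3n^5$ boxes are degenerate. Hence $\{s:\omega^s\in\mathcal E\}$ has density at most $(3/n)^{1/8}\le R^{-6C_1-2}$. Averaging \eqref{e:TV} over $s$ concludes the proof.
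\end{proof}

\section{Construction of the second invariant measure}\label{sec:persist}

The next result links linear growth to the nonlinear problem. It follows the averaging principle of stochastic persistence \cite{Ben}, with Theorem~\ref{theo:tight} supplying the compactness.

\begin{theorem}\label{theo:persist}
Suppose that there are $T,\gamma>0$ such that, in every instance of the setting (L), $\E[g(t+T)-g(t)]\ge\gamma$ for all $t\ge1$. Then, in the setting (N), the time-averaged laws of $\omega$ are tight, and each of their limit points is an invariant measure giving zero mass to $H$. In particular, there is an ergodic invariant measure with this property.
\end{theorem}

\begin{proof}
Let $v_t=z_t/\|z_t\|$. By Theorem~\ref{theo:tight} and Lemma~\ref{lem:apriori}, the laws of $(\omega_t,v_t)$ for $t\ge1$ are tight in $\CH^4\times\CH^4$. Consider any limit point of their averages over $[1,S]$ as $S\to\infty$. Let $(\tilde\omega_0,\tilde v)$ have this law, and solve \eqref{e:main} from $\tilde\omega_0$ with an independent noise. By the Feller property, $\tilde\omega$ is stationary. Let $\tilde J$ be the propagator along $\tilde\omega^\parallel$, and set $\xi_r=\log\|\tilde J_{0,r}\tilde v\|$.

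For a fixed noise path, $\xi_r$ is continuous in $(\tilde\omega_0,\tilde v)$. The increment $g(t+r)-g(t)$ is the same function of $(\omega_t,v_t)$ and of the noise after time $t$. These increments are bounded in $L^2$. Hence $\xi_r$ is integrable and, along our subsequence,
\[
\E\xi_r=\lim\frac1S\int_1^S\E[g(t+r)-g(t)]\,dt=\lim\int_0^r\E\,\frac{g(S+s)-g(1+s)}S\,ds\le0\;.
\]
For the inequality, note that the last quotient is bounded in $L^2$. Its positive part tends to zero in probability, because $\|z_t\|\le\|\omega_t\|$ is tight.

The relation $\omega^\perp=\|\omega^\perp\|v$ passes to the limit. On $\{\tilde\omega_0\notin H\}$, we therefore have $\xi_r=\log\|\tilde\omega_r^\perp\|-\log\|\tilde\omega_0^\perp\|$. This event is invariant, so on it $\xi_r$ is an integrable difference of two identically distributed random variables, and has mean zero. It follows that $\E[\xi_r;\tilde\omega_0\in H]\le0$ for all $r$.

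If $p=\P(\tilde\omega_0\in H)$ were positive, then conditioning on this event would put us in the setting (L). We would get
\[
\E[\xi_{1+nT};\tilde\omega_0\in H]\ge-\E|\xi_1|+pn\gamma\;,
\]
which is positive for large $n$. Thus $p=0$. The last claim follows by ergodic decomposition.
\end{proof}

\section{Behaviour of the transverse exponent for small viscosity}\label{sec:small}

Throughout this section, $\omega$ is a stationary solution in $H$.

\begin{theorem}\label{theo:lyap}
For every $\eps>0$ and all small enough $\nu$, there exists $T$ such that, in every instance of the setting (L),
\[
\E[g(t+T)-g(t)]\ge\nu^\eps T\qquad\text{for all $t\ge1$}\;.
\]
Furthermore, $\nu^\eps\le\lambda_\nu\lesssim1$.
\end{theorem}

By stationarity, we may relabel $[t,t+T]$ as $[0,T]$, with $z$ started at time $-1$ or earlier. The proof combines three statements. The first says that $z$ achieves the full operator norm on each time interval, up to a fixed power of $\nu$. A loss of order $\ell$ is natural here, since this is the time a noise of size $\sqrt\nu$ needs to escape from a saddle (compare \cite{HS}).

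\begin{proposition}\label{prop:glue}
There exist $C_\star>0$ and $\tau=\tau(\nu)\in(0,1)$ with the following property. For every integer $1\le T\le\nu^{-1}$, there is an event $\Omega_1$ with $\P(\Omega_1^c)\le\nu^4$ and $\E[|g(T)-g(0)|;\Omega_1^c]\le1$, on which:
\begin{itemize}
\item[(a)] For all integers $0\le s<t\le T$ such that $\|J_{s+\tau,t}\|\ge\nu$,
\[
g(t)-g(s)\ge\log\|J_{s+\tau,t}\|-C_\star\ell\;.
\]
\item[(b)] One has $g(T)-g(0)\ge-C\ell\int_0^T(1+\|\omega\|_1)\,dt$.
\end{itemize}
\end{proposition}

The second says that the operator norm does not decay over long times.

\begin{proposition}\label{prop:neutral}
There exists $\theta\in(0,1)$ such that, for $T=\lceil\nu^{-\theta}\rceil$, there is an event $\Omega_2$ with $\P(\Omega_2^c)\lesssim T^{-4}$ on which $\|J_{s,t}\|\ge\nu$ for all $0\le s<t\le T$.
\end{proposition}

The third says that it occasionally grows by a large amount.

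\begin{proposition}\label{prop:burst}
There exists $C_2$ such that, for every $N\ge1$, every small enough $\eps>0$ and all $\nu\le\nu(N,\eps)$, there is an integer $2\le T_1\lesssim_{N,\eps}\sqrt\ell$ with
\[
\P\bigl(\|J_{s,T_1}\|\ge\nu^{-N}\text{ for all }s\in[0,1]\bigr)\ge\nu^{C_2\eps}\;.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{theo:lyap}]
Take $T$ as in Proposition~\ref{prop:neutral}, $N=2C_\star+3$, and $\eps$ so small that $C_2\eps<\theta/2$. Call a window $[iT_1,(i+1)T_1]\subset[0,T]$ good if the corresponding time shift of the event in Proposition~\ref{prop:burst} occurs. The number $\mathcal N$ of good windows satisfies $\mathcal N\le T$ and $\E\mathcal N\ge\lfloor T/T_1\rfloor\nu^{C_2\eps}$.

On $\Omega_1\cap\Omega_2$, the function $g$ gains at least $(C_\star+3)\ell$ across each good window. The rest of $[0,T]$ consists of at most $\mathcal N+1$ intervals with integer endpoints, and $g$ loses at most $(C_\star+1)\ell$ across each of them. Hence
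\[
g(T)-g(0)\ge2\mathcal N\ell-(C_\star+1)\ell\qquad\text{on }\Omega_1\cap\Omega_2\;.
\]
By Proposition~\ref{prop:glue}(b) and the bound $\E\|\omega\|_1^2\lesssim1$, the event $\Omega_1\setminus\Omega_2$ contributes at least $-C\ell T\,\P(\Omega_2^c)^{1/2}\ge-C\ell$ to the expectation. Since also $\E[\mathcal N;(\Omega_1\cap\Omega_2)^c]\lesssim1$, we obtain
\[
\E[g(T)-g(0)]\ge2\ell\lfloor T/T_1\rfloor\nu^{C_2\eps}-C\ell\ge\nu^{C_2\eps}T\;.
\]
As $\eps$ can be taken arbitrarily small, this proves the first claim. Summing over consecutive intervals gives the lower bound on $\lambda_\nu$.

For the upper bound, use \eqref{e:L32} on $[0,t]$ and parabolic smoothing from $L^{3/2}$ to $L^2$ on $[t,t+1]$. The logarithm of the smoothing norm has bounded expectation by Lemma~\ref{lem:apriori}, so that $\lambda_\nu\lesssim\E\|\omega\|_1\lesssim1$.
\end{proof}

\subsection{Concatenation of time intervals}

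\begin{proof}[Proof of Proposition~\ref{prop:glue}]
By Lemma~\ref{lem:apriori}, we can fix $R_1=\nu^{-C_0}$ with $C_0\geq1$ so that the event
\begin{equation}\label{e:crude}
\tn\omega_{[i,i+1]}\le R_1\quad\text{for all integers }0\le i\le\nu^{-1}
\end{equation}
fails with probability smaller than any power of $\nu$. Consider the grid of mesh $1/\lceil R_1/\nu\rceil$ in $[0,T]$. Let $R=\nu^{-C'}$ with $C'$ large, and let $\tau=R^{-b}$.

For grid points $s<t$, choose a unit vector $\psi\in H^\perp$ with $\|J^*_{s+\tau,t}\psi\|\ge\frac12\|J_{s+\tau,t}\|$, as a measurable function of the path on $[s+\tau,t]$. Set $\phi_{s,t}=J^*_{s+\tau,t}\psi$. Let $\Omega_1$ be the event on which \eqref{e:crude} holds, $\Lambda(z_s)\le R$ at every grid point, and none of the events of Proposition~\ref{prop:control} for the pairs $(z_s,\phi_{s,t})$ occurs. The number of pairs is a power of $\nu^{-1}$ that does not depend on $C'$. By Theorem~\ref{theo:tight}, choosing $C'$ large makes $\P(\Omega_1^c)$ smaller than any prescribed power of $\nu$. The bound on $\E[|g(T)-g(0)|;\Omega_1^c]$ then follows from Cauchy--Schwarz.

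On $\Omega_1$, \eqref{e:bil} gives $\|J_{r,t}\|\le e^{CR_1T}$ for all $r\le t$. Suppose that $\|J_{s+\tau,t}\|\ge\nu$. Lemma~\ref{lem:freq}(b), applied to $r\mapsto J_{r,t}^*\psi$ with $X=R_1^3$, yields $\Lambda(\phi_{s,t})\le R_1^C\le R$. Consequently,
\[
\|z_t\|\ge|\scal{\phi_{s,t},J_{s,s+\tau}z_s}|\ge\tfrac12R^{-b'}\|J_{s+\tau,t}\|\,\|z_s\|\;.
\]
This proves (a), and in fact proves it for all pairs of grid points.

For (b), we claim that $\|J_{s,t}\|\ge1/2$ whenever $\int_s^t(1+\|\omega\|_1)\le c$, for some small $c$. Indeed, let $\eta_r=J_{s,r}e_{(0,1)}$. By \eqref{e:L32}, $\|\eta_r\|_{L^{3/2}}\lesssim1$. Moving the derivatives onto $e_{(0,1)}$ shows that $\scal{e_{(0,1)},\eta_r}$ has derivative $\lesssim1+\|\omega\|$, whence the claim. Each grid cell contributes $O(\nu)$ to the integral. We can thus cut $[0,T]$ at grid points into $\lesssim\int_0^T(1+\|\omega\|_1)$ intervals of this kind, and apply (a) to each of them.
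\end{proof}

\subsection{Casimirs prevent decay}

Under the Euler flow, the integral of a function of the vorticity is conserved separately in each half of the channel. Linearising the difference of the two integrals gives a conserved quantity for \eqref{e:lin}, that is, a solution of the adjoint equation in $H^\perp$. Viscosity and noise introduce errors of order $\sqrt\nu$, which could be amplified exponentially over the time $T$. However, amplification is possible only in polynomially many directions, and we have as many Casimirs as we like.

\begin{proof}[Proof of Proposition~\ref{prop:neutral}]
No exponent $C$ in this proof depends on $\theta$, which is chosen small at the end. Note that $\ell\le T$. Let $\Omega_2$ be the event on which \eqref{e:crude} holds and
\[
\|\omega_0\|\ge T^{-8}\;,\qquad\|\omega_0\|_1^2+\int_0^T\|\omega\|_1^2\,dt\le T^5\;,\qquad\sup_{t\le T}\|W_t\|_5\le T^5\;,
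\]
where $W_0=0$. By Lemma~\ref{lem:apriori}, $\P(\Omega_2^c)\lesssim T^{-4}$. The rest of the argument is deterministic.

\medskip\noindent\emph{Step 1.} The function $\tilde\omega=\omega-\sqrt\nu W$ solves
\[
\partial_t\tilde\omega+\{G\omega,\tilde\omega\}=q\;,\qquad q=\nu\Delta\omega-\sqrt\nu\{G\omega,W\}\;.
\]
Splitting the Fourier series at wave number $R_1$ and using \eqref{e:crude} gives $\|\nabla^2G\omega\|_{L^\infty}\lesssim1+\sqrt\ell\,\|\omega\|_1$. Since $\sqrt\nu\,T^5\le1$, the quantity $P=1+\|\tilde\omega\|_1^2$ satisfies
\[
\dot P+\nu\|\tilde\omega\|_2^2\lesssim\sqrt\ell\,P^{3/2}\;.
\]
In particular, $\frac d{dt}\sqrt P\lesssim\sqrt\ell\,P$, and the right-hand side has integral at most $T^C$. It follows that
\begin{equation}\label{e:H1}
\sup_{t\le T}\|\tilde\omega_t\|_1+\nu\int_0^T\|\tilde\omega\|_2^2\,dt\le T^C\;,\qquad\int_0^T\|q\|\,dt\le\sqrt\nu\,T^C\;.
\end{equation}
The second bound implies that $\|\tilde\omega_t\|\ge\frac12T^{-8}$ for all $t\le T$.

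\medskip\noindent\emph{Step 2.} We show that, over short times, $J$ is almost a contraction plus an operator of finite rank. Write $z\mapsto\{Gz,\omega\}$ as $A_1+A_2$, where $A_1$ acts on the modes $|j|\le K=\nu^{-C}$ and $A_2$ on the others. By \eqref{e:crude}, we can choose $K$ so that $\|A_2\|\le\nu$. The Hilbert--Schmidt norm of $A_1$ satisfies
\[
\|A_1\|_{\rm HS}^2\lesssim\sum_{|j|\le K}|j|^{-2}\|\omega\|_1^2\lesssim\ell\,\|\omega\|_1^2\;.
\]
Hence $\|A_1\|_{\rm HS}\le X$ for some deterministic integer $X\le T^C$.

Cut $[s,t]$ into $n_0=TX$ equal steps $[t_i,t_{i+1}]$, $0\le i<n_0$, and write $J_i=J_{t_i,t_{i+1}}$. By Duhamel's formula, $J_i$ is the sum of three terms: the advection-diffusion propagator, which is a contraction; an operator of Hilbert--Schmidt norm $O(1)$; and an operator of norm $O(\nu T/n_0)$. The second term has $\lesssim n_0^2$ singular values above $1/n_0$. Therefore
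\begin{equation}\label{e:rank}
J_i=S_i+F_i\;,\qquad\|S_i\|\le1+2/n_0\;,\qquad{\rm rank}\,F_i\le Cn_0^2\;.
\end{equation}
Fix an integer $n\le T^C$ larger than the sum of these bounds on the ranks.

\medskip\noindent\emph{Step 3.} Let $\Gamma\colon\R\to[0,1]$ be smooth, non-zero and supported in $(0,1)$. For $1\le k\le n$, set
\[
\Gamma_k(r)=\Gamma(nT^9|r|-k)\;,\qquad f^k={\rm sgn}(\sin y)\,\Gamma_k(\tilde\omega)\;.
\]
Since $\tilde\omega$ vanishes on the walls $y\in\{0,\pi\}$, each $f^k$ vanishes near them, and so is as smooth as $\tilde\omega$. It is odd in $y$ and changes sign under $y\mapsto y+\pi$, so that $f^k\in H^\perp$. The $f^k$ have disjoint supports.

To bound them from below, let $\tilde\Gamma_k$ be the odd primitive of $\Gamma_k$. One has $|\tilde\Gamma_k(r)|\gtrsim(nT^9)^{-1}$ for $|r|\ge2T^{-9}$. The set $\{|\tilde\omega|\ge2T^{-9}\}$ has measure at least $T^{-C}$, by H\"older's inequality and the bounds $\|\tilde\omega\|\ge\frac12T^{-8}$ and $\|\tilde\omega\|_{L^4}\le T^C$. As $\tilde\Gamma_k(\tilde\omega)$ has mean zero, Poincar\'e's inequality in $L^1$ gives
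\[
T^{-C}\le\|\tilde\Gamma_k(\tilde\omega)\|_{L^1}\lesssim\|f^k\|\,\|\tilde\omega\|_1\;.
\]
Thus, for every unit vector $(c_k)\in\R^n$, the function $f=\sum c_kf^k$ satisfies $T^{-C}\le\|f_r\|\le2\pi$ for all $r\le T$.

Locally, $f$ is a function of $\tilde\omega$, so that $\{\tilde\omega,f\}=0$. Its defect in the adjoint equation is therefore
\begin{align*}
\varrho&=\partial_tf+\nu\Delta f-L_\omega^*f\\
&={\rm sgn}(\sin y)\sum_kc_k\Gamma_k'(\tilde\omega)\,q+\nu\Delta f-\sqrt\nu\,G\{W,f\}\;.
\end{align*}
Since $\|\nabla\tilde\omega\|_{L^4}^2\lesssim\|\tilde\omega\|_1\|\tilde\omega\|_2$, one has $\|\Delta f\|\le T^C\|\tilde\omega\|_2$. By \eqref{e:H1}, we conclude that $\int_0^T\|\varrho\|\,dt\le\sqrt\nu\,T^C$.

\medskip\noindent\emph{Step 4.} Set $d_i=J^*_{t_i,t}f_t-f_{t_i}$. Then $d_{n_0}=0$ and
\[
\|d_i-J_i^*d_{i+1}\|\lesssim\int_{t_i}^{t_{i+1}}\|\varrho\|\,dr\;.
\]
The requirement that $F_i^*d_{i+1}=0$ for all $i$ imposes fewer than $n$ linear conditions on $(c_k)$. Some unit vector satisfies them all. For this choice, \eqref{e:rank} gives $\|d_0\|\lesssim\sqrt\nu\,T^C$, and hence
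\[
2\pi\|J_{s,t}\|\ge\|J_{s,t}^*f_t\|\ge\|f_s\|-\|d_0\|\ge T^{-C}-\sqrt\nu\,T^C\;.
\]
For $\theta$ small enough, the right-hand side exceeds $2\pi\nu$.
\end{proof}

\subsection{Bursts of exponential growth}

Let $e_\star=e_{(0,2)}$ be the lowest mode of $H$, and write $\omega=ae_\star+\omega'$ with $\omega'\perp e_\star$. We first show that the instability of the Kolmogorov flow $e_\star$ survives perturbations which need not be small in $\CH^1$ at any given time.

\begin{lemma}\label{lem:robust}
There exists $\lambda_0>0$ such that, for every $K$, there are $\delta,c>0$ with the following property. Let $\nu\le\delta$, and let $\omega$ be a bounded path in $H\cap\CH^5$ with
\[
\sup_{t\le S}\|\omega_t\mp e_\star\|\le\delta\;,\qquad\int_0^S\|\omega'\|_1^2\,dt\le K\;,
\]
for one choice of sign. Then $\|J_{0,S}\|\ge c\,e^{\lambda_0S/2}$.
\end{lemma}

\begin{proof}
The symmetry $f(x,y)\mapsto-f(-x,y)$ exchanges $\pm e_\star$, so we consider only $+e_\star$. Its velocity profile $U(y)$ is a multiple of $\cos2y$, and
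\[
\mathcal A:=-L_{e_\star}=-U\partial_x(1-4G)\;.
\]

We use the following theorem of Lin \cite{Lin}. Let $U$ be a smooth profile on an interval, with an inflection value $U_s$ such that $V=-U''/(U-U_s)$ is positive and bounded. If the lowest Dirichlet eigenvalue of $-\partial_y^2-V$ is $-k_{\max}^2<0$, then Rayleigh's equation has an unstable mode at every wave number in $(0,k_{\max})$.

On $(0,\pi)$ we have $V=4$ and $k_{\max}=\sqrt3$. Thus $\mathcal A$ has an unstable eigenfunction with wave number $1$ in $x$. It lies in the complexification of $H^\perp$. Indeed, $e^{t\mathcal A}$ preserves $H$, $H^\perp$ and the form $\|z\|^2-4\|z\|_{-1}^2$, and this form is positive definite on the modes of $H$ with $k=\pm1$.

We work in the closure of $H^\perp$ in $L^{3/2}$, whose norm we denote by $|\cdot|$. There, $\mathcal A$ is a compact perturbation of the generator of a group of isometries. Its spectrum in any half-plane $\{{\rm Re}\ge\eps\}$, $\eps>0$, therefore consists of finitely many eigenvalues of finite multiplicity, and $e^{t\mathcal A}$ decomposes accordingly \cite[Sec.~V.3]{EN}. Let $\lambda_0>0$ be the largest real part of these eigenvalues, and let $\Pi$ be the spectral projection for those that attain it. For some $\kappa\in(0,\lambda_0/8)$,
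\[
|e^{t\mathcal A}(1-\Pi)z|\lesssim e^{(\lambda_0-8\kappa)t}|z|\;,\qquad e^{(\lambda_0-\kappa)t}|\Pi z|\lesssim|e^{t\mathcal A}\Pi z|\lesssim e^{(\lambda_0+\kappa)t}|\Pi z|\;.
\]
Let $\mathcal C=\{z:|\Pi z|\ge e^{-4\kappa t_0}|z|\}$, with $t_0=t_0(K)$ large. We claim that, for $\delta$ small enough and $z_0\in\mathcal C$,
\begin{equation}\label{e:cone}
z_{t_0}\in\mathcal C\;,\qquad|\Pi z_{t_0}|\ge e^{\lambda_0t_0/2}|\Pi z_0|\;,\qquad\inf_{t\le t_0}|\Pi z_t|\gtrsim|\Pi z_0|\;.
\end{equation}
The lemma follows by iteration, starting from any non-zero $z_0\in\mathcal C\cap L^2$ and extending $\omega$ by $e_\star$ beyond time $S$.

Suppose that \eqref{e:cone} fails for a sequence $(\nu_n,\omega^n,z^n)$ with $\delta_n\to0$ and $|z_0^n|=1$. By \eqref{e:L32}, $z^n$ is bounded in $L^{3/2}$ on $[0,t_0]$, and by the equation it is weakly equicontinuous. Moreover, $\omega^n\to e_\star$ in $L^2$ and $\nabla G\omega^n\to\nabla Ge_\star$ in $L^3$, uniformly in time. Along a subsequence, $z_t^n$ thus converges weakly to a solution $z_t=e^{t\mathcal A}z_0$ of the limiting equation, with $z_0\in\mathcal C$ and $|\Pi z_0|\ge e^{-4\kappa t_0}$. By compactness, $\Pi z^n\to\Pi z$ and $\nabla Gz^n\to\nabla Gz$ strongly, uniformly in $t\le t_0$. This gives the last two bounds of \eqref{e:cone} for large $n$.

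For the first one, \eqref{e:L32} yields
\[
\frac d{dt}|z^n|\lesssim|\nabla Gz^n|+\|(\omega^n)'\|_1\,|z^n|\;.
\]
Since $\int_0^{t_0}\|(\omega^n)'\|_1\le\sqrt{Kt_0}$, and since $|z_t|\lesssim e^{(\lambda_0+\kappa)t_0}|\Pi z_0|$ for $t\le t_0$, Gronwall's lemma gives
\[
\limsup_n\frac{|z^n_{t_0}|}{|\Pi z^n_{t_0}|}\lesssim(1+t_0)\,e^{C\sqrt{Kt_0}+2\kappa t_0}\;.
\]
For $t_0$ large this is less than $e^{4\kappa t_0}$, which is a contradiction.
\end{proof}

It remains to estimate how often the flow is close to a large multiple of $e_\star$. We do this by pumping the lowest mode. As in Marchioro's argument \cite{Mar}, a suitable combination of energy and enstrophy does not see the pump.

\begin{proof}[Proof of Proposition~\ref{prop:burst}]
Set $A^2=\eps\ell$ and $T_1=\lceil MA\rceil$, with $M=M(N,\eps)$ to be chosen. Consider the quantities
\[
Z=\|\omega\|^2\;,\qquad Y=\|\omega\|^2-4\|\omega\|_{-1}^2\;,\qquad V=5\|\omega\|_{-1}^2-\|\omega\|^2\;.
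\]
All three are conserved by the nonlinearity. Every mode of $H$ other than $e_\star$ has $|j|^2\ge5$, so that
\[
\tfrac15\|\omega'\|^2\le Y\le\|\omega'\|^2\;,\qquad V\le a^2/4\;.
\]

Let $\Q$ be the law of the solution with the same initial distribution, but with the drift $5\nu a\,e_\star$ added to \eqref{e:main}. Up to martingales, It\^o's formula gives under $\Q$
\begin{align*}
dZ&\le\nu(B_1+2Z)\,dt\;,\\
dY&\le\nu\bigl(B_1-\tfrac25\|\omega'\|_1^2\bigr)\,dt\;,\\
dV&\ge\nu\bigl(5B_0-B_1+\tfrac12a^2\bigr)\,dt\ge\nu\bigl(5B_0-B_1+2V^+\bigr)\,dt\;.
\end{align*}
The first line, together with $d\scal Z\le4\nu B_1Z\,dt$, shows that $\E_\Q Z_t^2\lesssim e^{4\nu t}$. The second gives $\E_\Q Y_t\lesssim1$, and then
\[
\nu\,\E_\Q\int_t^{t+2/\nu}\|\omega'\|_1^2\,dr\lesssim1\qquad\text{for all $t$}\;.
\]
By \eqref{e:A2}, the third shows that $\E_\Q V$ reaches $1$ by a time $s_0/\nu$, with $s_0$ independent of $\nu$. After that time, $\E_\Q V_t\ge e^{2(\nu t-s_0)}$. The Paley--Zygmund inequality now yields a constant $c_1>0$ such that
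\[
\Q\bigl(a_t^2\ge2e^{2(\nu t-s_0)}\bigr)\ge c_1\qquad\text{for }\nu t\ge s_0\;.
\]

Define $s$ by $2e^{2(s-s_0)}=A^2$. By averaging, there is a deterministic $t\in[s/\nu,(s+1)/\nu]$ with $\E_\Q\int_t^{t+T_1}\|\omega'\|_1^2\lesssim T_1$. For a suitable constant $C_3$, the event
\[
\mathcal E_t=\Bigl\{|a_t|\ge A\;,\ \int_t^{t+T_1}\|\omega'\|_1^2\,dr\le C_3T_1\Bigr\}
\]
then has $\Q$-probability at least $c_1/2$. By Girsanov's theorem, the relative entropy $\mathsf h$ of $\Q$ with respect to $\P$ on $[0,t+T_1]$ satisfies
\[
\mathsf h\lesssim\nu\int_0^{t+T_1}\E_\Q a_r^2\,dr\lesssim A^2\;.
\]
We use the inequality $\Q(\mathcal E)\log(1/\P(\mathcal E))\le\mathsf h+\log2$ and the stationarity of $\P$. They give $\P(\mathcal E_0)\ge\nu^{C\eps}$, with $C$ independent of $M$ and $\eps$.

Under $\P$, It\^o's formula shows that the oscillations of $Z$ and $Y$ over $[0,T_1]$ have expectation $\lesssim\sqrt{\nu T_1}$. For $\eps$ small, the event on which $\mathcal E_0$ holds and both oscillations are at most $1$ therefore has probability at least $\nu^{C_2\eps}$.

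On this event, the time average of $Y$ is at most $C_3$, so that $\|\omega'\|\lesssim1$ throughout $[0,T_1]$. The continuous process $a$ satisfies $a^2=Z-\|\omega'\|^2$, and hence $\sup_{r\le T_1}\|\omega_r-a_0e_\star\|\lesssim1$. Now divide $\omega$ by $|a_0|$ and slow down time by the same factor. This turns $J_{s,T_1}$, for any $s\in[0,1]$, into a propagator to which Lemma~\ref{lem:robust} applies with
\[
\delta\lesssim1/A\;,\qquad K=2C_3M\;,\qquad S\ge MA^2/2\;.
\]
The value of $K$ does not depend on $\nu$, while $A\to\infty$ as $\nu\to0$. For small $\nu$, we thus obtain $\|J_{s,T_1}\|\ge c\,\nu^{-\lambda_0M\eps/4}$. It remains to choose $M=4(N+1)/(\lambda_0\eps)$.
\end{proof}

\appendix
\section{Useful bounds}

\begin{lemma}\label{lem:apriori}
Every stationary solution to \eqref{e:main} satisfies, for $p\ge1$ and $\eps>0$,
\[
\E\|\omega\|_1^2=\tfrac12B_1\;,\quad\E\|\omega\|^p\lesssim_p1\;,\quad\E\tn\omega_{[0,1]}^p\lesssim_p\nu^{-Cp}\;,\quad\P(\|\omega\|\le\eps)\lesssim\sqrt\eps\;.
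\]
For any solution, $\sup_t\E\tn\omega^p_{[t,t+1]}$ is bounded in terms of $\nu$, $p$ and a sufficiently high moment of $\|\omega_0\|_m$.
\end{lemma}

\begin{proof}
The moment bounds are standard \cite[Ch.~2]{KS}, and we only check their dependence on $\nu$. The contribution of the nonlinearity to $d\|\omega\|_m^2$ is
\[
\lesssim\|\omega\|_{m+1}\bigl(\|\omega\|_{1/2}\|\omega\|_m+\|\omega\|_{m-1}\|\omega\|_{3/2}\bigr)\;.
\]
After interpolating between $\CH^0$ and $\CH^{m+1}$, the norm $\|\omega\|_{m+1}$ appears with a power less than $2$. Up to a martingale, we therefore have
\[
d\|\omega\|_m^2\le\bigl(-\nu\|\omega\|_{m+1}^2+\nu^{-C}(1+\|\omega\|)^C\bigr)\,dt\;.
\]
It\^o's formula for powers of $\|\omega\|_m^2$ and the Burkholder--Davis--Gundy inequality give the claim.

The small ball estimate goes back to Kuksin \cite{Kuk}. The energy $E=\|\omega\|_{-1}^2$ has drift $\nu(B_0-2\|\omega\|^2)$ and quadratic variation at most $4\nu B_0E\,dt$. Applying It\^o's formula to $(\delta+E)^{3/4}$ and using stationarity, we get
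\[
\tfrac12B_0\,\E(\delta+E)^{-1/4}\le2\,\E\bigl(\|\omega\|^2(\delta+E)^{-1/4}\bigr)\le2\,\E\bigl(E^{1/4}\|\omega\|_1\bigr)\lesssim1\;.
\]
Letting $\delta\to0$ shows that $\E\|\omega\|^{-1/2}\lesssim1$.
\end{proof}

\begin{lemma}\label{lem:freq}
Let $R\ge\nu^{-1}$ and $h=R^{-4}$, and suppose that $\|\omega\|_5\le R$ on $[0,h]$. Let $z$ solve $\dot z=\nu\Delta z-L_\omega z$ or $\dot z=\nu\Delta z-L^*_\omega z$, with $z_0\ne0$. Then $z$ does not vanish, $\Lambda(z)$ is locally bounded on $(0,h]$, and:
\begin{itemize}
\item[(a)] $\Lambda(z_h)\le6\Lambda(z_0)^5$.
\item[(b)] If $\|z_0\|\le e^X\|z_h\|$ for some $X\ge R$, then $\Lambda(z_h)\le X^C$.
\end{itemize}
\end{lemma}

\begin{proof}
We use the Dirichlet quotient $Q=\|z\|_5^2/\|z\|_4^2$, as in \cite{BT}. By log-convexity of the Sobolev norms, $Q^{1/2}\le\Lambda\le Q^{5/2}$. The function $v=\Delta^2z$ solves $\dot v=\nu\Delta v+f$ with $\|f\|\lesssim R\|v\|_1$, by \eqref{e:bil}. Completing the square gives
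\[
\dot Q\le\frac{\|f\|^2}{2\nu\|v\|^2}\lesssim R^3Q\;,\qquad\Bigl|\frac d{dt}\log\|v\|+\nu Q\Bigr|\le\frac{\nu Q}2+CR^3\;.
\]
Thus $Q$ can at most double on $[0,h]$. Together with parabolic smoothing, this proves the first claims and (a).

For (b), we have $Q\ge Q(h)/2$ on $[h/2,h]$, so that
\[
\frac{\nu hQ(h)}8-1\le\log\frac{\|z_{h/2}\|_4}{\|z_h\|_4}\le\log\frac{R^C\|z_0\|}{\|z_h\|}\le X+C\log R\;,
\]
where the middle inequality is again parabolic smoothing. Hence $Q(h)\lesssim R^5X$.
\end{proof}

\begin{thebibliography}{HPRY24}
\bibitem[BT73]{BT} C.~Bardos and L.~Tartar. Sur l'unicit\'e r\'etrograde des \'equations paraboliques et quelques questions voisines. \emph{Arch. Rational Mech. Anal.} 50 (1973).
\bibitem[BBPS25]{BBPS} J.~Bedrossian, A.~Blumenthal and S.~Punshon-Smith. Non-uniqueness of stationary measures for stochastic systems with almost surely invariant manifolds. arXiv:2505.22903.
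\bibitem[BPS24]{BPS} J.~Bedrossian and S.~Punshon-Smith. Chaos in stochastic 2d Galerkin--Navier--Stokes. \emph{Comm. Math. Phys.} 405 (2024).
\bibitem[Ben18]{Ben} M.~Bena\"im. Stochastic persistence. arXiv:1806.08450.
\bibitem[BM88]{BM} E.~Bierstone and P.~Milman. Semianalytic and subanalytic sets. \emph{Publ. Math. IH\'ES} 67 (1988).
\bibitem[CZH21]{CZH} M.~Coti Zelati and M.~Hairer. A noise-induced transition in the Lorenz system. \emph{Comm. Math. Phys.} 383 (2021).
\bibitem[EN00]{EN} K.-J.~Engel and R.~Nagel. \emph{One-Parameter Semigroups for Linear Evolution Equations}. Springer, 2000.
\bibitem[HM06]{HM} M.~Hairer and J.~C.~Mattingly. Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing. \emph{Ann. of Math.} 164 (2006).
\bibitem[HPRY24]{HPRY} M.~Hairer, S.~Punshon-Smith, T.~Rosati and J.~Yi. Lower bounds on the top Lyapunov exponent for linear PDEs driven by the 2D stochastic Navier--Stokes equations. arXiv:2411.10419.
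\bibitem[HR23]{HR} M.~Hairer and T.~Rosati. Spectral gap for projective processes of linear SPDEs. arXiv:2307.07472.
\bibitem[HS26]{HS} M.~Hairer and D.~Stacy. Asymptotics of Lyapunov exponents and phase transitions for fluids with degenerate forcing. arXiv:2607.05097.
\bibitem[Kuk08]{Kuk} S.~Kuksin. On distribution of energy and vorticity for solutions of 2D Navier--Stokes equation with small viscosity. \emph{Comm. Math. Phys.} 284 (2008).
\bibitem[KS12]{KS} S.~Kuksin and A.~Shirikyan. \emph{Mathematics of Two-Dimensional Turbulence}. Cambridge University Press, 2012.
\bibitem[LLL26]{LLL} Z.~Lian, R.~Liu and K.~Lu. Unique ergodicity for the projective process of the 2D Navier--Stokes equation with nondegenerate noise. arXiv:2608.18075.
\bibitem[Lin03]{Lin} Z.~Lin. Instability of some ideal plane flows. \emph{SIAM J. Math. Anal.} 35 (2003).
\bibitem[Mar86]{Mar} C.~Marchioro. An example of absence of turbulence for any Reynolds number. \emph{Comm. Math. Phys.} 105 (1986).
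\bibitem[Mat99]{Mat} J.~C.~Mattingly. Ergodicity of 2D Navier--Stokes equations with random forcing and large viscosity. \emph{Comm. Math. Phys.} 206 (1999).
\bibitem[PSR26]{PSR} S.~Punshon-Smith and T.~Rosati. Unique ergodicity of projective cocycles over the 2D stochastic Navier--Stokes equations. arXiv:2609.01697.
\end{thebibliography}
\end{document}
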